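\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareM\unskip
athOperator{\Ker}{Ker}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On P\'olya's conjecture for the clamped plate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
P\'olya's conjecture for the clamped plate asserts that each eigenvalue is bounded below by the leading term of Weyl's law. We prove it for the first $110$ eigenvalues of every open set of finite measure in dimension two or three. For all other eigenvalues we prove it up to a factor $0.988$ in the plane and $0.982$ in space, where the classical factors are $1/3$ and $3/7$. Corresponding results hold for the buckling problem. The proofs bound the number of eigenvalues by the spectral flow of a positive path of unitary matrices.
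\end{abstract}

\section{Introduction}

The frequencies of a clamped plate $\Omega\subset\R^d$ are governed by the eigenvalues $\Gamma_k$ of $\Delta^2$ with Dirichlet boundary conditions. By Weyl's law $\Gamma_k$ is asymptotic to
$$ (2\pi)^4\Bigl(\frac{k}{\omega_d|\Omega|}\Bigr)^{4/d}, $$
where $\omega_d$ is the volume of the unit ball. P\'olya conjectured that for a fixed membrane the analogous expression is a lower bound for every single eigenvalue, and he proved this for tiling domains \cite{po}. The same assertion for the plate and for operators of higher order is known as the generalized P\'olya conjecture, see \cite{kkt}. In this paper we prove it, with no assumption on the shape of $\Omega$, for $d=2,3$ and $k\le 110$. We do not settle it for all $k$. What we show for arbitrary $k$ is that it cannot fail by more than $1.2\%$ in the plane and $1.8\%$ in space.

The classical estimate for arbitrary domains is due to Levine--Protter \cite{lp}, who extended the method of Berezin and Li--Yau \cite{be}\cite{ly}. It gives the conjectured inequality with an additional factor $d/(d+4)$. See also \cite{la}. Later work has added terms of lower order, as Melas did for the membrane \cite{me}; a recent reference is \cite{jl}. These results bound sums of eigenvalues, for which the leading constant is already sharp, and the factor is lost in the passage from the sum to its largest term. For the membrane Wang--Xie have recently reduced this loss \cite{wx1}\cite{wx2}; in the plane the coefficient in \cite{wx1} is about $0.538$ instead of $1/2$. For the buckling problem the corresponding bound of Gesztesy--Laptev--Mitrea--Sukhtaiev has the factor $(d+2)/(d+4)$ \cite{glms}. We replace it by $0.995$ in the plane and $0.994$ in space.

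Without a factor the inequality is known for special domains and for the lowest eigenvalues. It holds whenever P\'olya's conjecture for the membrane does, hence for tiling domains, for balls \cite{flps} and for spherical shells \cite{li}. On arbitrary domains the solution of Rayleigh's conjecture \cite{na}\cite{ab} yields it for $k\le2$ in the plane and for $k\le 4$ in space.

Our approach does not pass through sums of eigenvalues. We sweep $\Omega$ by parallel hyperplanes, once forward and once back, and thereby attach to every test function a closed loop in a Hermitian vector space. If the Rayleigh quotient of the function is small, then the symplectic area of the loop exceeds its energy. The dimension of a space of such loops is at most the spectral flow through $1$ of a path of monodromy matrices. Their eigenvalues all turn in the same direction, so this spectral flow is bounded by the phase of the determinant, which is proportional to $|\Omega|$. The monotonicity and the resulting count are classical in the theory of canonical systems; they go back to Krein, see \cite{gk}\cite{ys}. Our contribution is the construction of the loops. About $\Omega$ it uses only that differential operators do not enlarge supports.

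A loop that gave the constant one would involve a square root of a differential operator, and this does enlarge supports. For the plate we can afford to replace the square root by an operator of second order, which accounts for the small error. At high frequencies the estimate has room to spare. As in \cite{me}, this is converted into a correction of lower order, here by means of Riesz's rearrangement inequality. The correction outweighs the error for $k\le110$.

\tableofcontents

\section{Eigenvalues of plates}

Let $d\ge2$ and let $\Omega\subset\R^d$ be a nonempty open set of finite measure. We denote its indicator function by $\chi$. Functions are complex valued, scalar products are antilinear in the first variable, and the Fourier transform $v\mapsto\hat v$ is normalized to be unitary.

\begin{ddd}
The $k$-th eigenvalue of the {\rm clamped plate} resp.\ of the {\rm buckling problem} is
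$$\Gamma_k=\inf_E\max_{0\ne v\in E}\frac{\|\Delta v\|^2}{\|v\|^2}\qquad\mbox{resp.}\qquad
\Lambda_k=\inf_E\max_{0\ne v\in E}\frac{\|\Delta v\|^2}{\|\nabla v\|^2}\ ,$$
where $E$ runs through the $k$-dimensional subspaces of $C_c^\infty(\Omega)$.
\end{ddd}

For $\kappa>0$ we write
$$W(\kappa)=(2\pi)^{-d}\omega_d\,|\Omega|\,\kappa^d\ .$$
P\'olya's inequality for the plate is then $k\le W(\Gamma_k^{1/4})$, and for the buckling problem it is $k\le W(\Lambda_k^{1/2})$. The first implies the second. Indeed, $\|\nabla v\|^2\le\|v\|\,\|\Delta v\|$, hence
\begin{equation}\label{compare}
\Lambda_k^2\ge\Gamma_k\ .
\end{equation}

We split the variables as $(t,x')\in\R\times\R^{d-1}$ and the frequencies as $\xi=(\xi_1,\xi')$. Throughout we use the abbreviations
$$s=|\xi'|^2\ ,\qquad y=|\xi|^2-1=\xi_1^2+s-1\ .$$
Note that $|\xi|^4-1=2(y+\frac12y^2)$ and $|\xi|^4-|\xi|^2=y+y^2$. Thus both problems are covered by the following notion.

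\begin{ddd}
Let $\mu>0$. A finite-dimensional subspace $E\subset C_c^\infty(\Omega)$ is called {\rm $\mu$-negative} if
$$\int_{\R^d}(y+\mu y^2)\,|\hat v(\xi)|^2\,d\xi<0\qquad\mbox{for all }0\ne v\in E\ .$$
\end{ddd}

If $\Gamma_k<1$, then there is a $\frac12$-negative space of dimension $k$. If $\Lambda_k<1$, then there is a $1$-negative space of dimension $k$. The threshold $1$ is no restriction since $W(\Gamma_k^{1/4})$ and $W(\Lambda_k^{1/2})$ are invariant under dilations of $\Omega$.

\section{Spectral flow and the area of loops}

\subsection{Positive paths of unitaries}

We recall the two facts about canonical systems that we need, together with their proofs (compare \cite{gk}\cite{ys}).

\begin{lem}\label{flow}
Let $U:\R\to{\rm U}(r)$ be real analytic with $U(0)=1$, and assume that $-iU^*U'$ is positive definite everywhere. Then
$$\sum_{0<\lambda<1}\dim\Ker(U(\lambda)-1)\le\frac1{2\pi}\int_0^1\tr(-iU^*U')\,d\lambda\ .$$
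\end{lem}

\begin{proof}
By Rellich's theorem \cite[Ch.~II, \S 6]{ka} there are an orthonormal basis $e_j(\lambda)$ and real functions $\theta_j(\lambda)$, all analytic in $\lambda$, with $Ue_j=e^{i\theta_j}e_j$ and $\theta_j(0)=0$. Differentiating we get $\theta_j'=\langle e_j,-iU^*U'e_j\rangle>0$. Hence $\theta_j$ takes a value in $2\pi\mathbb Z$ at most $\theta_j(1)/2\pi$ times on $(0,1)$. Now sum over $j$.
\end{proof}

The left hand side is the spectral flow of $U$ through $1$ on the open interval, since all crossings are positive.

\begin{prop}\label{loops}
Let $B:[0,T]\to M_r(\C)$ be bounded and measurable with $B(t)\ge\varepsilon>0$. Let $F$ be a finite-dimensional space of functions $w\in H^1([0,T],\C^r)$ with $w(0)=w(T)$ such that for all $0\ne w\in F$
\begin{equation}\label{area}
\int_0^T\langle w',B^{-1}w'\rangle\,dt<\Im\int_0^T\langle w,w'\rangle\,dt\ .
\end{equation}
Then
$$\dim F\le\frac1{2\pi}\int_0^T\tr B(t)\,dt\ .$$
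\end{prop}

\begin{proof}
Endow $L^2([0,T],\C^r)$ with the scalar product $\langle u,w\rangle_B=\int\langle u,Bw\rangle\,dt$. The operator $D=-iB^{-1}\partial_t$, defined on the periodic $H^1$-functions, is selfadjoint and has compact resolvent. Inequality (\ref{area}) says that $\|Dw\|_B^2<\langle w,Dw\rangle_B$. Therefore $\dim F$ is at most the number of eigenvalues $\lambda$ of $D$ with $\lambda^2<\lambda$, that is, with $0<\lambda<1$.

Let $Y(t,\lambda)$ be the solution of $\partial_tY=i\lambda BY$ with $Y(0,\lambda)=1$. It is unitary and analytic in $\lambda$. Put $U(\lambda)=Y(T,\lambda)$. The multiplicity of $\lambda$ as an eigenvalue of $D$ is $\dim\Ker(U(\lambda)-1)$. From $\partial_t(Y^*\partial_\lambda Y)=iY^*BY$ it follows that
$$-iU^*U'=\int_0^TY^*BY\,dt\ .$$
This matrix is positive definite and its trace is $\int\tr B\,dt$. The assertion follows from Lemma \ref{flow}.
\end{proof}

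\subsection{The loop of a test function}

\begin{ddd}
Let $q:\R^{d-1}\to[0,\infty)$ be bounded, measurable and compactly supported, let $m:\R^{d-1}\to[1,\infty)$ be bounded and measurable, and let $p$ be a real polynomial on $\R^d$. We call $(q,m,p)$ a {\rm $\mu$-admissible triple} if for all $\xi\in\R^d$
\begin{equation}\label{adm}
m(\xi')\bigl(p(\xi)^2+\xi_1^2\bigr)-2q(\xi')p(\xi)\le y+\mu y^2\ .
\end{equation}
\end{ddd}

The following proposition is the basis of all our estimates.

\begin{prop}\label{count}
If $(q,m,p)$ is $\mu$-admissible and $E$ is $\mu$-negative, then
$$\dim E\le\frac{2}{(2\pi)^d}\int_{\R^{d-1}}q(\xi')\int_{\R^d}\frac{|\hat\chi(\eta)|^2}{m(\xi'+\eta')}\,d\eta\,d\xi'\ .$$
In particular, for $m=1$,
$$\dim E\le W(1)\cdot\frac2{\omega_d}\int_{\R^{d-1}}q(\xi')\,d\xi'\ .$$
\end{prop}

\begin{proof}
We regard functions on $\R^d$ as functions of $t$ with values in $H=L^2(\R^{d-1})$. Let $Q$ and $M$ be the Fourier multipliers on $H$ with symbols $q$ and $m$, and let $P_t$ be multiplication by $\chi_t=\chi(t,\cdot)$. After a translation we may assume that all elements of $E$ are supported in $(0,L)\times\R^{d-1}$.

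For $v\in E$ let $\varphi=p(-i\nabla)v\in C_c^\infty(\Omega)$. By (\ref{adm}) and Plancherel's theorem
\begin{equation}\label{strict}
\int_0^L\bigl(\langle\varphi,M\varphi\rangle+\langle\partial_tv,M\partial_tv\rangle\bigr)dt<2\Re\int_0^L\langle Cv,C\varphi\rangle\,dt\qquad(v\ne0)
\end{equation}
holds with $C=Q^{1/2}$. Since $E$ is finite-dimensional, there is an orthogonal projection $\Pi$ on $H$ of finite rank such that (\ref{strict}) also holds with $C=\Pi Q^{1/2}$. We fix this $C$ and identify the range of $\Pi$ with $\C^r$.

Define
$$X(t)=C\int_0^t\varphi(\tau)\,d\tau\ ,\qquad Z(t)=Cv(t)\ ,\qquad w_\pm=X\mp iZ\ .$$
As $Z$ vanishes at both ends of $[0,L]$, we have $w_\pm(0)=0$ and $w_+(L)=w_-(L)$. Hence
$$w(t)=w_+(t)\ \mbox{ for }t\in[0,L]\ ,\qquad w(t)=w_-(2L-t)\ \mbox{ for }t\in[L,2L]$$
is a closed loop, and it depends linearly on $v$.

First we compute its area. We have that
$$\langle w_+,w_+'\rangle-\langle w_-,w_-'\rangle=2i\bigl(\langle Z,X'\rangle-\langle X,Z'\rangle\bigr)\ .$$
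Integration by parts gives
\begin{equation}\label{areaw}
\Im\int_0^{2L}\langle w,w'\rangle\,dt=4\Re\int_0^L\langle Z,X'\rangle\,dt=4\Re\int_0^L\langle Cv,C\varphi\rangle\,dt\ .
\end{equation}

Next we estimate its energy. Let $f_\pm=\varphi\mp i\partial_tv$. These functions are supported in $\Omega$, so $f_\pm(t)=P_tf_\pm(t)$. With $S_t=CP_tM^{-1/2}$ it follows that
$$w_\pm'=Cf_\pm=S_tM^{1/2}f_\pm\ .$$
For $\varepsilon>0$ put $B(t)=B(2L-t)=S_tS_t^*+\varepsilon$, $t\in[0,L]$. Since $S_t^*B(t)^{-1}S_t\le1$,
\begin{align*}
\int_0^{2L}\langle w',B^{-1}w'\rangle\,dt&\le\int_0^L\bigl(\langle f_+,Mf_+\rangle+\langle f_-,Mf_-\rangle\bigr)dt\\
&=2\int_0^L\bigl(\langle\varphi,M\varphi\rangle+\langle\partial_tv,M\partial_tv\rangle\bigr)dt\ .
\end{align*}
By (\ref{strict}) and (\ref{areaw}) the loop satisfies (\ref{area}) whenever $v\ne0$. In particular $v\mapsto w$ is injective. We apply Prop.~\ref{loops} and let $\varepsilon\to0$ to obtain
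$$\dim E\le\frac1\pi\int_0^L\tr S_tS_t^*\,dt\le\frac1\pi\int_\R\|M^{-1/2}P_tQ^{1/2}\|_{\rm HS}^2\,dt\ .$$

For almost every $t$ we have $\chi_t\in H$, and then the last operator has, after Fourier transformation, the integral kernel
$$(2\pi)^{-(d-1)/2}\,m(\zeta')^{-1/2}\,\hat\chi_t(\zeta'-\xi')\,q(\xi')^{1/2}\ .$$
Integrating its square and using Plancherel's theorem in $t$ yields the first assertion. The second follows from $\|\hat\chi\|^2=|\Omega|$.
\end{proof}

{\bf Remark.} The function $q=(1-s)_+^{1/2}$ has integral $\omega_d/2$ and would give P\'olya's inequality. However, evaluating (\ref{adm}) on the unit sphere shows that there $2qp\ge p^2+\xi_1^2$, so this $q$ would force $p=|\xi_1|$ on the sphere. No polynomial has this property.

\section{Estimates for all eigenvalues}\label{all}

\begin{lem}\label{triple}
Let $c>0$ and $0<b\le\sqrt\mu$. Define
$$\ell=c+b(1+c^2-s)\ ,\qquad
q=\begin{cases}\dfrac{1-s+\ell^2}{2\ell}&\mbox{if }s\le1+c^2\ ,\\[2mm] 0&\mbox{if }s>1+c^2\ .\end{cases}$$
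Then $(q,1,\ell)$ is $\mu$-admissible, and $q\ge(1-s)_+^{1/2}$.
\end{lem}

\begin{proof}
For $s\le1+c^2$ we have $\ell\ge c$, hence $q\ge0$. The inequality of the arithmetic and geometric means gives $q\ge(1-s)^{1/2}$ for $s\le1$. Condition (\ref{adm}) is equivalent to
$$\ell^2-2q\ell+1-s\le\mu y^2\ .$$
For $s\le1+c^2$ the left hand side vanishes. For $\sigma:=s-1>c^2$ it equals $\ell^2-\sigma$. If $\ell\ge0$, then $\ell^2\le c^2<\sigma$. If $\ell<0$, then $\ell^2\le b^2\sigma^2\le\mu y^2$, because $y\ge\sigma$.
\end{proof}

We denote the constant that Prop.~\ref{count} associates with this triple by
$$C_d(b,c)=\frac2{\omega_d}\int_{\R^{d-1}}q\,d\xi'\ .$$
It can be computed explicitly. On the support of $q$
\begin{equation}\label{qformula}
q=\frac\ell2+\frac1{2b}-\frac{c(1+bc)}{2b\,\ell}\ .
\end{equation}
Let $a=c+b(1+c^2)$, so that $\ell=a-bs$, and let $z=\sqrt{1-c/a}$. For $d=2$ we integrate over $|\xi'|\le\sqrt{1+c^2}$. For $d=3$ we use $\ell\in[c,a]$ as the variable of integration. The result is
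\begin{align*}
C_2(b,c)&=\frac4\pi\sqrt{1+c^2}\,\Bigl(\frac{2a+c}6+\frac1{2b}-\frac{c(1+bc)}{2ab}\,\frac{\artanh z}z\Bigr)\ ,\\
C_3(b,c)&=\frac3{2b}\Bigl(\frac{a^2-c^2}4+\frac{a-c}{2b}-\frac{c(1+bc)}{2b}\log\frac ac\Bigr)\ .
\end{align*}

For the plate we choose $b=\frac{12}{17}$ and $c=\frac14$. Then $b^2=\frac{144}{289}<\frac12$ and $a=1$. We write $C_d=C_d(\frac{12}{17},\frac14)$ and get
\begin{align*}
C_2&=\frac{\sqrt{17}}{12\pi}\Bigl(13-\frac5{\sqrt3}\log(2+\sqrt3)\Bigr)<1.00601\ ,\\
C_3&=\frac{17}8\Bigl(\frac{49}{64}-\frac5{12}\log2\Bigr)<1.01323\ .
\end{align*}
For the buckling problem we choose $b=\frac56$ and $c=\frac15$. Then $a=\frac{16}{15}$. We write $K_d=C_d(\frac56,\frac15)$ and get
\begin{align*}
K_2&=\frac{4\sqrt{26}}{5\pi}\Bigl(\frac{89}{90}-\frac{21}{40\sqrt{13}}\log\frac{4+\sqrt{13}}{\sqrt3}\Bigr)<1.0043\ ,\\
K_3&=\frac95\Bigl(\frac{143}{180}-\frac7{50}\log\frac{16}3\Bigr)<1.0082\ .
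\end{align*}

\begin{theorem}\label{main1}
Let $\Omega\subset\R^d$ be an open set of finite measure. Then for all $k\ge1$
$$k\le C_d\,W(\Gamma_k^{1/4})\qquad\mbox{and}\qquad k\le K_d\,W(\Lambda_k^{1/2})\ .$$
In particular, for $d=2$
$$\Gamma_k\ge0.988\,\Bigl(\frac{4\pi k}{|\Omega|}\Bigr)^2\ ,\qquad\Lambda_k\ge0.995\,\frac{4\pi k}{|\Omega|}\ ,$$
and for $d=3$
$$\Gamma_k\ge0.982\,\Bigl(\frac{6\pi^2k}{|\Omega|}\Bigr)^{4/3}\ ,\qquad\Lambda_k\ge0.994\,\Bigl(\frac{6\pi^2k}{|\Omega|}\Bigr)^{2/3}\ .$$
\end{theorem}

\begin{proof}
Let $\kappa>\Gamma_k^{1/4}$. By a dilation we may assume $\kappa=1$. Then there is a $\frac12$-negative space of dimension $k$, and Prop.~\ref{count} together with Lemma \ref{triple} gives $k\le C_dW(\kappa)$. Let $\kappa$ decrease to $\Gamma_k^{1/4}$. The proof for $\Lambda_k$ is the same with $\mu=1$. The numerical factors are lower bounds for $C_d^{-4/d}$ and $K_d^{-2/d}$.
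\end{proof}

{\bf Remark.} The first assertion holds in every dimension, but the parameters $b,c$ were chosen for $d=2,3$. For large $d$ they should be changed.

\section{P\'olya's inequality for the first eigenvalues}

In this section $d\in\{2,3\}$, and $\ell,q$ are the functions of Lemma \ref{triple} with $b=\frac{12}{17}$, $c=\frac14$. We write $\sigma=s-1$, thus $\ell=(5-12\sigma)/17$ and $y\ge\sigma$.

\subsection{A triple with a weight}

We modify the triple such that $m=2$ at high frequencies. For $\sigma\le\frac1{16}$, that is for $\ell\in[\frac14,1]$, let
$$\delta=q-\ell=\frac{17}{24}-\frac5{24\,\ell}-\frac\ell2\ .$$
Then
\begin{equation}\label{delta}
-1\le\delta/\ell\le\tfrac15\ .
\end{equation}
The first inequality holds since $q\ge0$. The second is equivalent to $16.8\,\ell^2-17\ell+5\ge0$, and this polynomial has negative discriminant. Define
$$\tilde q=\begin{cases}q+\delta^2/(13\ell)&\mbox{if }\sigma\le\frac1{16}\ ,\\ \ell/14&\mbox{if }\frac1{16}<\sigma\le\frac1{14}\ ,\\ 0&\mbox{if }\sigma>\frac1{14}\ ,\end{cases}
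\qquad m=\begin{cases}1&\mbox{if }\sigma<\frac38\ ,\\2&\mbox{if }\sigma\ge\frac38\ ,\end{cases}$$
and $p=\ell+y/4$.

\begin{lem}\label{triple2}
The triple $(\tilde q,m,p)$ is $\frac12$-admissible. Furthermore $\tilde q\ge(1-s)_+^{1/2}$, and $\tilde C_d:=\frac2{\omega_d}\int\tilde q\,d\xi'$ satisfies
$$\tilde C_2<1.007\ ,\qquad\tilde C_3<1.0152\ .$$
\end{lem}

\begin{proof}
(1) Let $\sigma<\frac38$. Since $\xi_1^2=y-\sigma$, condition (\ref{adm}) reads
$$(\tilde q-p)^2\le\tilde q^{\,2}+\sigma+\tfrac12y^2\ .$$
We have that $(\tilde q-p)^2\le\frac87(\tilde q-\ell)^2+\frac12y^2$. Hence it is enough to show
\begin{equation}\label{suff}
\tfrac17(\tilde q-\ell)^2\le2\tilde q\ell-\ell^2+\sigma\ .
\end{equation}
For $\sigma\le\frac1{16}$ the right hand side is $\frac2{13}\delta^2$. By (\ref{delta}) the left hand side is at most $\frac17(\frac{66}{65})^2\delta^2\le\frac2{13}\delta^2$. For $\frac1{16}<\sigma<\frac38$ we have $0<\ell<\frac14$. If $\sigma\le\frac1{14}$, then the right hand side of (\ref{suff}) is $\frac17\ell^2+\sigma-\ell^2\ge\frac17\ell^2$, which bounds the left hand side. If $\sigma>\frac1{14}$, then (\ref{suff}) becomes $\frac87\ell^2\le\sigma$, which is true.

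(2) Let $\sigma\ge\frac38$, so that $\ell\le\frac1{34}$. We have to show that
$$G(y):=y+\tfrac12y^2-2(p^2+y-\sigma)=\tfrac38y^2-(1+\ell)y+2\sigma-2\ell^2$$
is nonnegative for $y\ge\sigma$. By $2\sigma=(5-17\ell)/6$ the minimum of $G$ on $\R$ is
$$\tfrac16-\tfrac{25}6\ell-\tfrac83\ell^2\ .$$
This concave function of $\ell$ is positive at $-1$ and at $\frac1{34}$, hence in between. If $\ell<-1$, then $G$ increases on $[0,\infty)$, so it suffices to consider $y=\sigma$. There $p=\frac5{17}-\frac{31}{68}\sigma\in[-\frac\sigma2,0]$, and $G(\sigma)=\sigma+\frac12\sigma^2-2p^2>0$.

(3) It remains to estimate the integrals. We have that
$$\frac{\delta^2}\ell=\frac\ell4-\frac{17}{24}+\frac{409}{576\,\ell}-\frac{85}{288\,\ell^2}+\frac{25}{576\,\ell^3}\ .$$
On the set $\frac1{16}<\sigma\le\frac1{14}$ we use $\tilde q\le\frac1{56}$. This set has length $\frac1{112}$ in the variable $s$ and length less than $\frac1{224}$ in the variable $|\xi'|$.

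Let $d=2$. Put $\xi_0=\sqrt{17}/4$ and $I_j=\int_0^{\xi_0}\ell^{-j}d\xi'$. Then
$$I_{-1}=\tfrac34\xi_0\ ,\quad I_1=\tfrac2{\sqrt3}\log(2+\sqrt3)\,\xi_0\ ,\quad I_2=2\xi_0+\tfrac12I_1\ ,\quad I_3=4\xi_0+\tfrac34I_2\ .$$
It follows that
$$\int_0^{\xi_0}\frac{\delta^2}\ell\,d\xi'=\frac{889}{1536}I_1-\frac{335}{384}\xi_0<0.008\ ,$$
hence $\tilde C_2\le C_2+\frac4\pi\bigl(\frac{0.008}{13}+\frac1{56\cdot224}\bigr)<1.007$.

For $d=3$
$$\int_0^{17/16}\frac{\delta^2}\ell\,ds=\frac{17}{12}\Bigl(\frac{409}{288}\log2-\frac{187}{192}\Bigr)<0.0148\ ,$$
hence $\tilde C_3\le C_3+\frac32\bigl(\frac{0.0148}{13}+\frac1{56\cdot112}\bigr)<1.0152$.
\end{proof}

\subsection{The correction term}

Since $1/m$ equals $1$ or $\frac12$, Prop.~\ref{count} and Lemma \ref{triple2} show that any $\frac12$-negative space $E$ fulfills
\begin{equation}\label{corr}
\dim E\le W(1)\Bigl(\tilde C_d-\frac1{2|\Omega|}\int_{\R^d}|\hat\chi(\eta)|^2g(\eta')\,d\eta\Bigr)\ ,
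\end{equation}
where
$$g(\eta')=\frac2{\omega_d}\int_{|\xi'+\eta'|^2\ge11/8}(1-|\xi'|^2)_+^{1/2}\,d\xi'\ .$$
We bound $g$ from below by a function whose integral against $|\hat\chi|^2$ has a geometric meaning. Let $\alpha=3/\sqrt{10}$ and
$$\Phi(u)=4-\frac6{1+u^2}+\frac2{1+4u^2}=\frac{2u^2(8u^2-1)}{(1+u^2)(1+4u^2)}\ .$$
We denote the first component of $\eta'$ by $\eta_2$.

\begin{lem}\label{kernel}
We have that $4g(\eta')\ge\Phi(\alpha\eta_2)$.
\end{lem}

\begin{proof}
Both sides are even, so let $\eta_2\ge0$. Put $u=\alpha\eta_2$ and $h=\eta_2-\frac7{40}$. If $8u^2\le1$, then $\Phi(u)\le0$ and there is nothing to prove. Assume $8u^2>1$; then $h>0$.

If $\xi_2\ge1-h$, then $|\xi'+\eta'|\ge\frac{47}{40}>\sqrt{11/8}$. Hence $g(\eta')\ge F_d(h)$, where $F_d(h)$ is the fraction of the volume of the unit ball of $\R^d$ that lies in the half-space $\xi_2\ge1-h$. On $[0,2]$ we have $4F_3(h)=3h^2-h^3$. The quotient $F_3'/F_2'$ increases on $(0,1)$, and $F_2(1)=F_3(1)=\frac12$. Therefore $F_2\ge F_3$ on $[0,1]$. On $[1,2]$ both functions are concave, so they are at least $h/2$. For $h\ge2$ they equal $1$.

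For $h\le1$ we use $(1+u^2)(1+4u^2)\ge9u^2$. It implies $\Phi(u)\le\frac85\eta_2^2-\frac29$, and
$$3h^2-h^3-\tfrac85\bigl(h+\tfrac7{40}\bigr)^2+\tfrac29=(1-h)\bigl(h^2-\tfrac25h+\tfrac4{25}\bigr)+\tfrac29-\tfrac{209}{1000}>0\ .$$
For $1\le h\le2$ we have $\eta_2\le\frac{47}{40}h$, hence
$$\Phi(u)\le\frac{16u^2}{4u^2+5}\le\frac{4u}{\sqrt5}\le\frac{12}{\sqrt{50}}\cdot\frac{47}{40}\,h<2h\ .$$
For $h\ge2$ the assertion follows from $\Phi\le4$.
\end{proof}

Let $R$ be the radius of a ball with the same measure as $\Omega$, and define
$$\gamma_2(R)=\frac\alpha{2\pi R}\Bigl(1-\frac{\alpha^2}{2R^2}\Bigr)\ ,\qquad
\gamma_3(R)=\frac{3\alpha}{16R}\Bigl(1-\frac{\alpha^2}{2R^2}\Bigr)\ .$$

\begin{lem}\label{riesz}
After a suitable rotation of $\Omega$
$$\int_{\R^d}|\hat\chi(\eta)|^2\,\Phi(\alpha\eta_2)\,d\eta\ge8\,|\Omega|\,\gamma_d(R)\ .$$
\end{lem}

\begin{proof}
For a unit vector $e$ and $\tau>0$ let $D_\tau f=f(\cdot+\tau e)-f$. The function $D_\tau\chi$ takes the values $0,\pm1$, and it cannot take the same nonzero value at two points differing by $\tau e$. Hence $\|D_\tau^2\chi\|^2\ge2\|D_\tau\chi\|^2$. With $X=2-2\cos(\tau\,e\cdot\eta)$ this means
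$$\int|\hat\chi|^2(X^2-X)\,d\eta\ge\|D_\tau\chi\|^2=|\Omega\,\triangle\,(\Omega+\tau e)|\ .$$
We average over $\tau$ with the probability density $\alpha^{-1}e^{-\tau/\alpha}$. Since
$$X^2-X=4-6\cos(\tau\,e\cdot\eta)+2\cos(2\tau\,e\cdot\eta)\ ,$$
we obtain
$$\int|\hat\chi|^2\,\Phi(\alpha\,e\cdot\eta)\,d\eta\ge J(\Omega,e):=\int_0^\infty|\Omega\,\triangle\,(\Omega+\tau e)|\,\alpha^{-1}e^{-\tau/\alpha}\,d\tau\ .$$

The mean of $J(\Omega,e)$ over all directions is
$$2|\Omega|-2\int_\Omega\int_\Omega\rho(|x_1-x_2|)\,dx_1\,dx_2\ ,$$
where $\rho(\tau)$ is a positive multiple of $\tau^{1-d}e^{-\tau/\alpha}$. By Riesz's rearrangement inequality \cite[Theorem 3.7]{ll} this mean does not increase if $\Omega$ is replaced by the ball $B_R$. Thus $J(\Omega,e)\ge J(B_R,e)$ for some $e$, and we rotate $\Omega$ such that $e$ is the second coordinate vector.

For $d=2$ resp.\ $d=3$ the measure of $B_R\,\triangle\,(B_R+\tau e)$ is
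$$8\int_0^{\tau/2}(R^2-u^2)_+^{1/2}\,du\ge4R\tau-\frac{\tau^3}{3R}$$
resp.
$$4\pi\int_0^{\tau/2}(R^2-u^2)_+\,du\ge2\pi R^2\tau-\frac{\pi\tau^3}6\ .$$
The averages of $\tau$ and $\tau^3$ are $\alpha$ and $6\alpha^3$. This gives $J(B_R,e)\ge8|B_R|\gamma_d(R)$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{main2}
Let $\Omega$ be an open subset of finite measure of $\R^2$ or $\R^3$. Then P\'olya's inequality
$$\Gamma_k\ge(2\pi)^4\Bigl(\frac k{\omega_d|\Omega|}\Bigr)^{4/d}$$
holds for $1\le k\le110$.
\end{theorem}

\begin{proof}
Assume that it fails for some $k\le110$. Then there is $\kappa>\Gamma_k^{1/4}$ with $W(\kappa)<k$. By a dilation we arrange that $\kappa=1$, and we rotate $\Omega$ as in Lemma \ref{riesz}. There is a $\frac12$-negative space of dimension $k$. From (\ref{corr}) and Lemmas \ref{kernel} and \ref{riesz} we conclude that
\begin{equation}\label{final}
k\le W(1)\bigl(\tilde C_d-\gamma_d(R)\bigr)\ .
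\end{equation}

Now $W(1)=R^2/4$ for $d=2$ and $W(1)=2R^3/(9\pi)$ for $d=3$. By Theorem \ref{main1} we have $W(1)>0.98$, hence $R>1.9$. In this range $\gamma_d$ is decreasing. Furthermore $W(1)<110$ implies $R<21$ for $d=2$ and $R<11.6$ for $d=3$. Since
$$\gamma_2(21)>0.0071\ ,\qquad\gamma_3(11.6)>0.01528\ ,$$
Lemma \ref{triple2} shows that $\tilde C_d-\gamma_d(R)<1$. Then (\ref{final}) gives $k<W(1)$, a contradiction.
\end{proof}

\section{Applications}

Let $\Omega$ be an open subset of finite measure of $\R^2$ or $\R^3$.

(I) By (\ref{compare}) the previous theorem carries over to the buckling problem.

\begin{cor}
For $1\le k\le110$ we have that $\Lambda_k\ge4\pi^2\bigl(k/(\omega_d|\Omega|)\bigr)^{2/d}$.
\end{cor}

(II) The error in Theorem \ref{main1} may be moved from the constant to the index, because $C_2<1+\frac1{166}$ and $C_3<1+\frac1{75}$.

\begin{cor}
For all $k\ge1$
$$\Gamma_{k+\lceil k/166\rceil}\ge\Bigl(\frac{4\pi k}{|\Omega|}\Bigr)^2\ \mbox{ if }d=2\ ,\qquad
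\Gamma_{k+\lceil k/75\rceil}\ge\Bigl(\frac{6\pi^2k}{|\Omega|}\Bigr)^{4/3}\ \mbox{ if }d=3\ .$$
\end{cor}

(III) For real $\nu\ge2$ let $\Gamma_k^{(\nu)}$ be defined like $\Gamma_k$, with $\int|\xi|^{2\nu}|\hat v|^2d\xi$ in place of $\|\Delta v\|^2$. For integral $\nu$ these are the Dirichlet eigenvalues of $(-\Delta)^\nu$. Jensen's inequality gives $\Gamma_k^{(\nu)}\ge\Gamma_k^{\nu/2}$, and therefore:

\begin{cor}
Let $\nu\ge2$. Then $k\le C_d\,W\bigl((\Gamma_k^{(\nu)})^{1/(2\nu)}\bigr)$ for all $k$. For $k\le110$ the factor $C_d$ can be omitted.
\end{cor}

{\bf Remark.} The number $110$ has not been optimized. However, the error $\tilde C_d-1$ in (\ref{final}) is independent of $R$, while the correction $\gamma_d(R)$ tends to zero. By the remark following Prop.~\ref{count} no admissible triple removes the error, so the conjecture for all $k$ needs a further idea.

\end{document}
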